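# Choiceless polynomial time with linear algebra and symmetric choice does not capture polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time query that is not definable in choiceless polynomial time with counting, even if that logic is extended simultaneously by all linear-algebraic operators over the integers and finite rings and by witnessed symmetric choice. The query is isomorphism of coloured graphs with very small colour classes.

## 1. Introduction

The central open problem of descriptive complexity is whether some logic captures polynomial time (P) on unordered structures. Hella [Hel] showed that generalised quantifiers of bounded arity do not suffice. Ó Conghaile and Dawar [OD] gave Hella's games a comonadic semantics. They closed by pointing to linear-algebraic quantifiers, which escape Hella's theorem, and to games over other categories. We address the question behind that programme: can such operators capture P?

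**Previous results.**

- Lichter [Lic] separated rank logic from P. Dawar, Grädel and Lichter [DGL] extended this to all linear-algebraic operators over *fields*. Their query amounts to solving linear equations over $\mathbb Z/2^i$, so it leaves open the solvability quantifiers over rings proposed in [DGHKP].
- Over $\mathbb Z$, lower bounds are known for particular algorithms [BG, LP, Gka].
- OpenAI [O1] separated choiceless polynomial time with counting (CPT) from P. The query is a linear system over $\mathbb F_3$, so it leaves open CPT with rank operators.
- The extension CPT+WSC by witnessed symmetric choice [LS] is strictly stronger than CPT [O2], and has remained a candidate for P.

**New results.** Section 2 defines a logic $\mathcal L$ that extends CPT by all linear-algebraic predicates on integer matrices and by symmetric choice, nested arbitrarily.

Let $Q$ be the class of finite structures $(V;\to,\preceq,\sim,V_0,V_1)$, with three binary and two unary relations, such that

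1. $\sim$ is an equivalence relation whose classes have size at most $\log\log|V|$, and
2. some isomorphism from $(V_0,\to)$ to $(V_1,\to)$ maps every vertex to a $\sim$-equivalent vertex.

Isomorphism of graphs with colour classes of size $b$ is decidable in time $(b!)^{O(1)}|V|^{O(1)}$ [FHL]. Hence $Q$ is in P.

**Theorem 1.** *$Q$ is not definable in $\mathcal L$. In particular, none of the following captures P, and neither does their combination:*

1. *fixed-point logic with counting and solvability quantifiers over $\mathbb Z$ and all finite rings;*
2. *CPT with rank operators;*
3. *CPT+WSC.*

**Theorem 2.** *For every $k$ there are two structures that differ on $Q$ but agree on all sentences of $k$-variable infinitary logic with all linear-algebraic quantifiers in the sense of Section 2.*

To my knowledge, each of the three separations in Theorem 1 was open. Theorem 2 extends the separation in [DGL] from fields to rings. We make no claim about group order logic [Dah], or about symmetric choice combined with an operator that changes the underlying structure.

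**Method.** The proof has three ingredients.

- An unsolvable system over $\mathbb Z/2^q$ is hidden inside a system over $\mathbb F_2$. Integer linear algebra can then access it only to a 2-adic precision far below $q$.
- Every part of the structure is replicated over large sets of "positions". This forces all computed objects to have small supports.
- Further hard instances encode linear orders on the positions. These orders destroy the automorphisms that symmetric choice needs, but the logic cannot read them.

Several ideas are borrowed. The parity gadgets come from [CFI], and the transfer of hereditarily supported sets from [BGS, DRR]. Enlarging a CFI group by coordinates attached to faces, so that small orbits force small supports, is due to [O1]; we use alternating groups where that paper uses Heisenberg groups. Our signed measures and the invertibility argument at the prime 2 descend from Lichter's blurers [Lic]. The treatment of odd primes follows [DGP]. Splitting variables into additive pieces is a standard secret-sharing device, and invisible rigidity goes back to [GS].

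## 2. The logic

We use the presentation of CPT in [LS]. *Objects* are the atoms (the elements of the input structure) and the hereditarily finite sets over them. We write $\mathrm{TC}(a)$ for the transitive closure of $a$.

Terms are built from variables, $\emptyset$, Atoms, Pair, Union, Unique, Card, comprehension and iteration. Formulas are Boolean combinations of equalities and input relations. An iteration term comes with a polynomial $p$ and computes $b_0=\emptyset$, $b_{i+1}=\mathsf s(\bar a,b_i)$. It returns the first fixed point if this is reached within $p(|V|)$ steps with all $|\mathrm{TC}(b_i)|\le p(|V|)$. Otherwise it returns $\emptyset$.

The logic $\mathcal L$ has two further kinds of formula.

**Linear-algebraic predicates.** Objects $X,S$ encode integer $X\times X$ matrices
$$B_i(x,z)=\sum_{k\in\mathbb N:\ (i,k,x,z)\in S}(-2)^k\qquad(i\in\mathbb N).$$
Every finite list of integer matrices can be encoded in this way. A predicate $\Lambda(X,S)$ is *linear-algebraic* if it has the same value on any two lists that are simultaneously similar modulo every positive integer. We admit all such predicates, computable or not.

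Moduli and thresholds can be passed as scalar matrices. So these predicates cover rank and all other similarity-invariant operators over fields, Smith normal form, and solvability over $\mathbb Z/N$. They cover solvability over $\mathbb Z$, which is equivalent to solvability modulo every $N$. A linear system over a finite ring reduces to one over $\mathbb Z$: write each unknown as an integer combination of all ring elements, and add slack variables for the addition table.

**Symmetric choice.** Take terms $\mathsf r,\mathsf s$, a formula $\varphi$ and a polynomial $p$. A *run* on $\bar a$ is a sequence $b_0=\emptyset,c_0,b_1,\dots,b_l$ with
$$c_i\in\mathsf r(\bar a,b_i),\qquad b_{i+1}=\mathsf s(\bar a,b_i,c_i).$$
Its length, and the sizes of the transitive closures of all states $b_i$ and choice sets $\mathsf r(\bar a,b_i)$, must be at most $p(|V|)$. The run is *accepting* if $\varphi(\bar a,b_l)$ holds.

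The choice formula says that an accepting run exists. We admit it if, on every structure, every choice set in every accepting run is an orbit of some group of automorphisms of the structure.

This includes the WSC operator of [LS]. Record the history in the state, replace an empty choice set by $\{\emptyset\}$, and let $\varphi$ check the fixed point, the witnessing automorphisms and the output formula. Failure of witnessing is also expressible, by omitting the output formula and negating.

## 3. The structures

Fix $K\ge27$ and put
$$n=20K^2,\quad m=8Kn,\quad h=m+4K,\quad q=mh+1,\quad d=2^q+1,\quad r=5Kd.$$
Let $R=\mathbb Z/2^q$. Let $M$ be a power of $2^{rdn^2}$ that is sufficiently large in terms of $K$.

### 3.1 The hidden system

Let $T$ be the complete ternary tree of depth $h$. For $\xi\in R^T$ define linear forms indexed by $j\in T\cup\{*\}$:
$$\alpha_v(\xi)=\xi_v-\sum_{v'\text{ child of }v}\xi_{v'},\qquad \alpha_*(\xi)=\xi_{\rm root}.$$
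For $\beta\in\{0,1\}$, the system $\Sigma_\beta$ has the constraints $\alpha_v=0$ for $v\in T$ and $\alpha_*=\beta\,2^{q-1}$. The constraints $\alpha_v=0$ force $\xi=0$, so $\Sigma_1$ is unsolvable.

Each node $v$ has $r$ *pieces* $(v,1),\dots,(v,r)$. An assignment $a$ of elements of $R$ to the pieces determines $\hat a\in R^T$ by $\hat a_v=\sum_i a_{(v,i)}$. Let $P_j$ be the set of pieces of the at most four nodes occurring in $\alpha_j$.

For each $j$ we define a matrix $L$ over $\mathbb F_2$.

- There is a *row block* for each $I\subseteq P_j$ with $|I|\le d$.
- There is a *column block* for each pair $I\subsetneq I'\subseteq P_j$ with $|I'|\le d$.

In both cases the entries of the block are indexed by $R^I$, and $I$ is called its *scope*. The matrix $L$ sends a function $\eta:R^I\to\mathbb F_2$ in column block $(I,I')$ to the vector that has $\eta$ in row block $I$ and $\eta$, viewed as a function on $R^{I'}$, in row block $I'$. A vector $x=(x_I)$ indexed by the rows *represents* the function $\sum_Ix_I$ on $R^{P_j}$.

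**Lemma 3.**

(a) Vectors in the image of $L$ represent zero. Conversely, if $x$ represents zero and is supported on scopes containing $I_0$, then $x=L\eta$ with $\eta$ supported on scopes containing $I_0$.

(b) The indicator function of $\alpha_j(\hat a)=0$ is represented by a vector $x_j^0$ supported on scopes of size at most $d-2$.

*Proof.* (a) The first claim is immediate. Every function on $R^I$ is uniquely a sum of components $f_{I'}$, for $I_0\subseteq I'\subseteq I$, where $f_{I'}$ depends only on the coordinates in $I'$ and vanishes whenever a coordinate in $I'\setminus I_0$ is zero. Use column block $(I',I)$ to move each component of $x_I$ to row block $I'$. By uniqueness of the decomposition on $R^{P_j}$, the resulting vector is zero.

(b) Decompose the indicator with $I_0=\emptyset$. Its $I'$-component is an $|I'|$-fold finite difference of a function $R\to\mathbb F_2$. This vanishes for $|I'|\ge2^q$, because $\mathbb F_2[R]\cong\mathbb F_2[X]/(X-1)^{2^q}$. ∎

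Put $x_j^1=x_j^0$ for $j\in T$. Obtain $x_*^1$ from $x_*^0$ by shifting one piece of the root by $2^{q-1}$. Then $x_j^\beta$ represents the indicator of constraint $j$ of $\Sigma_\beta$.

### 3.2 One instance

*Gadget* $j$ has $n$ *sites*, joined by the *edges* of a complete graph. We use the following weighted *factors*.

| factor $f$ | weight $w(f)$ |
|---|---|
| a node of $T$ | $1$ |
| a pair of pieces of one node | $1/(rd)$ |
| a triple of sites of one gadget | $1/n^2$ |

A piece *knows* its node and the pairs containing it. A scope knows what its pieces know. A site or edge knows the triples containing it.

Given sets $U_f$ of $M^{w(f)}$ *positions*, an *instance* has four kinds of vertex. In each case $u$ assigns a position in $U_f$ to every factor $f$ known by the preceding data.

1. There is a piece vertex $(p,u,a)$ for each piece $p$ and $a\in R$. Its scope is $\{p\}$.
2. There is a *flow unknown* (edge, row block, $u,a$) for each $a\in R^I$, where $I$ is the scope. It has two vertices, one for each value in $\mathbb F_2$.
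3. There is a *site unknown* (site, column block, $u,a$), again with two vertices.
4. There is an *equation* (site, row block, $u,a$). Its left side is the sum of the flow unknowns of this row on all edges at the site, plus this row of $L$ applied to the site unknowns at the site. All these unknowns carry the restrictions of $u$. The equation has one vertex for each assignment to its unknowns.

The data preceding $u$ form the *colour* of a vertex. The colour together with $u$ is its *class*. The number of colours and the class sizes depend only on $K$. Every vertex knows factors of total weight at most $4+1+1=6$.

There are arcs of three kinds:

- $(p,u,a)\to(p,u,a+1)$;
- from each vertex of kinds 2–4 to the piece vertices $(p,u,a_p)$ for $p$ in its scope, with $u$ restricted;
- from each equation vertex to the vertices of its assignment.

### 3.3 The whole structure

Take two disjoint families $(U_f^0)_f$ and $(U_f^1)_f$ of position sets. A *label* is an ordered pair $\lambda=(u,u')$ of distinct elements of some $U_f^i$. For each such label take an instance built over the *other* family, $1-i$. Take two further instances over family $0$, with vertex sets $V_0$ and $V_1$.

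Add the positions and labels as vertices, each forming its own class, with arcs $u\to\lambda\to u'$. Add arcs from each instance vertex to its positions and to its label, if it has one.

Colour the positions, and separately the labels, by $(i,f)$. Refine the colour of each instance vertex by the colour of its label, or by $V_0$ or $V_1$. Let $\preceq$ be a linear preorder whose classes are the colours. The $\sim$-classes are the classes, except that corresponding classes of $V_0$ and $V_1$ are merged.

Call the universe $\Omega$. Since $M$ is large, $|\Omega|\le M^9$ and condition 1 of $Q$ holds.

A *right-hand side* $t$ assigns a bit to every equation. The structure $\mathfrak A(t)$ is obtained by adding a loop at every equation vertex whose assignment satisfies its equation.

### 3.4 Symmetries

Let $\Gamma$ be the automorphism group of the loopless structure. It contains three kinds of element:

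- the position permutations $\Pi=\prod_{i,f}\mathrm{Sym}(U_f^i)$;
- *shifts* $g$, which rotate each piece class by an element of $R$ and act correspondingly on all indices $a$;
- *translations* $y$, which add a bit to each unknown.

Let $\Gamma_0$ be the 2-group of products $yg$. Then $\Gamma=\Gamma_0\rtimes\Pi$. Indeed, an automorphism that fixes the positions fixes all classes. It rotates each piece class. After these rotations are undone it preserves every unknown, so it is a translation.

Write $\partial y$ for the vector of left sides evaluated at $y$. An element $\sigma=y\rho$, where $\rho$ is a product of a shift and a position permutation, maps $\mathfrak A(t)$ onto $\mathfrak A(\sigma\cdot t)$, where
$$\sigma\cdot t=\sigma_*t+\partial y,\qquad \sigma_*t=\rho t.$$

Let $\mathcal T$ and $Y$ be the spaces of right-hand sides and of translations that do not depend on the positions of *triple* factors. Put $Z=\{y\in Y:\partial y=0\}$. A shift, translation or right-hand side is *constant* if it does not depend on $u$ at all; it may depend on the instance. An element $yg$ is constant if $y$ and $g$ are.

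Let $\beta$ assign a bit to each instance. Let $t_\beta$ be the constant right-hand side that equals $x_j^{\beta(\lambda)}$ at the first site of gadget $j$ in instance $\lambda$, and is zero elsewhere. The elements of $t_\beta+\partial Y$ are called *admissible of type $\beta$*.

Our reference structure is $\mathfrak A(t_0)$, where $\beta\equiv0$. Put $G=\mathrm{Aut}\,\mathfrak A(t_0)$, so $\Pi\le G$. Let $G^c$ be the group of constant elements of $G\cap\Gamma_0$.

**Lemma 4.**

(a) If $\sigma\in\Gamma_0$ maps an admissible right-hand side of type $\beta$ to one of type $\beta'$, then $\beta=\beta'$. If $yg\in G^c$, then $\hat g=0$ in every instance.

(b) An element of $G$ with image $\pi\in\Pi$ maps admissible right-hand sides of type $\beta$ to admissible ones of type $\pi\beta$.

(c) Let $p\ne p'$ be pieces of one node, and fix an instance. The constant shift by $+1$ at $p$ and $-1$ at $p'$ is the shift part of an element of $G^c$ that moves only vertices of this instance whose scope meets $\{p,p'\}$.

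*Proof.* (a) In one instance, fix a position for every factor, and let $g$ be the shift part of $\sigma$ at these positions. Summing over the sites of gadget $j$ gives $g_*x_j^\beta+x_j^{\beta'}\in\operatorname{im}L$. So the two vectors represent the same function. For $j\in T$ this gives $\alpha_j(\hat g)=0$, hence $\hat g=0$. For $j=*$ it then gives $\beta=\beta'$.

(b) The claim is clear for $\Pi$. Let $yg\in G\cap\Gamma_0$, so that $\partial y=t_0+g_*t_0\in\mathcal T$. Freezing the triple positions in $y$ shows that this vector lies in $\partial Y$. The space $\partial Y$ is shift-invariant and is a direct sum over instances and gadgets. In each gadget $t_\beta$ is a shift of $t_0$, and shifts commute. Hence $t_\beta+g_*t_\beta\in\partial Y$, and the claim follows.

(c) For this shift $g$, the vector $x_j^0+g_*x_j^0$ represents zero. It is supported on scopes $I$ that meet $\{p,p'\}$ and have size at most $d-2$. Move each such block to $I\cup\{p,p'\}$ and apply Lemma 3(a) with $I_0=\{p,p'\}$. This writes the vector as $L\eta$, with $\eta$ supported on scopes meeting $\{p,p'\}$. Now translate by $\eta$ at the first site of gadget $j$, for each $j$. ∎

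Call an admissible $t$ *rigid* if there are linear orders on the sets $U_f^i$ such that its type satisfies $\beta(u,u')=1\iff u<u'$. By Lemma 4, $G$ permutes the rigid right-hand sides, and
$$\mathrm{Aut}\,\mathfrak A(t)\le\Gamma_0\quad\text{for rigid }t. \tag{1}$$

Suppose $\beta(V_0)=0$. A class-preserving isomorphism between two instances is given by a shift and a translation. So Lemma 4(a) also gives
$$\mathfrak A(t_\beta)\in Q\iff\beta(V_1)=0. \tag{2}$$

It therefore suffices to show that, for large $K$, a given sentence of $\mathcal L$ has the same value on all rigid $\mathfrak A(t)$.

## 4. Twisting objects

Let $E$ be a set of edges, used in the same way in all instances. A site is *heavy* for $E$ if at least $n/3$ of its edges are in $E$, and *light* otherwise. Define:

- $\mathcal T_E$, the elements of $\mathcal T$ supported on light sites;
- $Y_E$, the elements of $Y$ that vanish on the flow unknowns of $E$ and on the site unknowns of heavy sites;
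- $Z_E=Z\cap Y_E$.

These spaces are $\Gamma$-invariant and shrink as $E$ grows.

**Lemma 5.** Let $E\subseteq E'$ with $|E'|<n^2/6$.

(a) For every $\delta\in\mathcal T_E$ there is $y\in Y_E$ with $\delta+\partial y\in\mathcal T_{E'}$.

(b) $\mathcal T_E\cap\partial Y\subseteq\partial Y_E$.

Both statements also hold for constant data.

*Proof.* Every gadget has an $E'$-light site. Any two $E$-light sites of a gadget are joined by a path of length two that avoids $E$. A flow along this path moves the value of $\delta$ from one end to the other. This proves (a).

For (b), let $\delta=\partial y\in\mathcal T_E$. In each gadget, place the sum of all site values of $y$ at one light site, and call the result $y'$. Then $\delta+\partial y'$ is supported on light sites and sums to zero over the sites of each gadget. Moving it to a single light site removes it. ∎

A *window* is a set of at most $K^2n=n^2/20$ edges. Let $\mathcal H$ consist of the objects $a$ such that each element of $\{a\}\cup\mathrm{TC}(a)$ is fixed by $Z_e$ for some $e$ with $|e|\le Kn$.

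For a set $a\in\mathcal H$, let $e(a)$ be the first such $e$ in a fixed enumeration. For an atom $x$, let $e(x)$ be

- its edge, if $x$ belongs to a flow unknown;
- all edges at its site, if $x$ belongs to a site unknown or an equation;
- empty otherwise.

Then $Y_{e(x)}$ fixes $x$. Let $\mathcal H_E$ be the set of objects in $\mathcal H$ fixed by $Z_E$. The group $\Gamma$ preserves each $\mathcal H_E$ and the function $e$.

**Lemma 6.** For every window $E$ and $\delta\in\mathcal T_E$ there is a permutation $\tau_\delta=\tau^E_\delta$ of $\mathcal H_E$ with the following properties.

(a) $\tau_{\delta+\delta'}=\tau_\delta\tau_{\delta'}$, and $\sigma\tau_\delta=\tau_{\sigma_*\delta}\,\sigma$ for $\sigma\in\Gamma$.

(b) $\tau_{\partial y}=y$ on $\mathcal H_E$ if $y\in Y_E$ and $\partial y\in\mathcal T_E$.

(c) $\tau^E_\delta$ and $\tau^{E'}_\delta$ agree on $\mathcal H_E\cap\mathcal H_{E'}$ if $\delta\in\mathcal T_{E\cup E'}$.

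(d) $\tau_\delta$ preserves $e$, membership, cardinality and being an atom. It fixes all pure sets and all atoms $x$ with $e(x)\subseteq E$.

*Proof.* We use induction on rank, for all windows simultaneously. For each $e$ with $|e|\le Kn$, choose $y_e\in Y_E$ with $\delta+\partial y_e\in\mathcal T_{E\cup e}$. For atoms $x$ and sets $a$ in $\mathcal H_E$, put
$$\tau_\delta(x)=y_{e(x)}x,\qquad \tau_\delta(a)=\bigl\{\,y_{e(b)}\,\tau^{e(b)}_{\delta+\partial y_{e(b)}}(b):b\in a\,\bigr\}.$$

By Lemma 5(b), any other choice has the form $y_e+y'+z$ with $y'\in Y_{E\cup e}$, $\partial y'\in\mathcal T_{E\cup e}$ and $z\in Z_E$. In the atom case, $y'$ and $z$ fix $x$. In the set case, $y'$ cancels against $\tau_{\partial y'}$ by induction, while $z$ commutes with $\tau$ and permutes the members $b$ of $a$ with $e(b)=e$. So the definition is independent of the choices.

Choosing the translations $\sigma y_e\sigma^{-1}$ proves the second identity in (a). In particular $\tau_\delta$ commutes with $Z$, so it maps $\mathcal H_E$ into itself. The other identities follow from these choices:

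- $y_e+y'_e$ for additivity;
- $y_e=y$ for (b);
- $y_e\in Y_{E\cup E'}$ with $\delta+\partial y_e\in\mathcal T_{E\cup E'\cup e}$ for (c).

Thus $\tau_\delta$ is an involution that preserves stabilisers in $Z$, and so it preserves $e$. The displayed map on members preserves $e$ and is injective for each value of $e$, so cardinality is preserved. For $b\in\mathcal H_E$, properties (a)–(c) show that the displayed image of $b$ is $\tau^E_\delta(b)$, so membership is preserved. The last sentence of (d) is immediate. ∎

Let $t\in\mathcal T$, and let $\bar a$ be a tuple of at most $K$ objects of $\mathcal H$. A *$t$-realisation* of $\bar a$ is a tuple $y\,\tau^E_\delta(\bar a)$, where $E$ is a window containing every $e(a_i)$, $y\in Y$, and
$$\delta=t+t_0+\partial y\in\mathcal T_E.$$
It is a counterpart in $\mathfrak A(t)$ of the tuple $\bar a$ in $\mathfrak A(t_0)$.

**Lemma 7.**

(a) The $t$-realisations of $\bar a$ form one $Z$-orbit. All of them can be obtained from any one of the allowed windows $E$.

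(b) Subtuples of realisations are realisations. Let $\bar a'$ realise $\bar a$, with $|\bar a|<K$. For every $b\in\mathcal H$ there is $b'$ such that $(\bar a',b')$ realises $(\bar a,b)$, and for every $b'\in\mathcal H$ there is such a $b$.

(c) Realisation preserves equality, membership, cardinality, the size of transitive closures and the basic operations of CPT. It carries the relations of $\mathfrak A(t_0)$ to those of $\mathfrak A(t)$.

(d) If $\bar a'$ is a $t$-realisation of $\bar a$ and $\gamma\in G$, then $\gamma\bar a'$ is a $(\gamma\cdot t)$-realisation of $\gamma\bar a$.

*Proof.* Realisations exist by Lemma 5(a). To enlarge $E$ to $E'$, choose $y'\in Y_E$ with $\delta+\partial y'\in\mathcal T_{E'}$. By Lemma 6, $(y+y')\tau_{\delta+\partial y'}=y\tau_\delta$ on $\mathcal H_E$. By Lemma 5(b), two choices of $y$ for the same $E$ differ by an element of $Z$ and an element of $Y_E$, and the latter cancels in the same way. This proves (a).

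For (b), enlarge the window $\bigcup_i e(a_i)$ by $e(b)$ or $e(b')$, and apply the map or its inverse.

For (c), equality, membership and cardinality are covered by Lemma 6(d). By (b), realisation then preserves first-order formulas over $(\mathcal H,\in)$ with at most $K$ variables. This gives the basic operations, transitivity, and hence the size of the least transitive superset. On the atoms in $\bar a$, the map is just $y$, which is an isomorphism from $\mathfrak A(t_0)$ to $\mathfrak A(t+\delta)$. Finally, $\delta$ vanishes at every equation vertex in $\bar a$, because its site is heavy.

Part (d) follows from Lemma 6(a) and $\gamma\cdot t_0=t_0$. ∎

## 5. Supports

Let $N_f$ be the normal closure in $G$ of $\mathrm{Alt}(U_f^0)\times\mathrm{Alt}(U_f^1)$. For an object or tuple $a$, put
$$\mathrm{bad}(a)=\{f:N_f\text{ does not fix }a\}.$$
This set is constant on $G$-orbits. An object $a$ is *$\kappa$-tame* if $\mathrm{bad}(b)$ has weight at most $\kappa$ for all $b\in\{a\}\cup\mathrm{TC}(a)$. It is *tame* if it is $K/3$-tame.

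**Lemma 8.** Let $A\cong\mathrm{Alt}(U_f^i)$ act on a set $O$ with $|O|\le M^K$, normalising a transitive 2-group $P\le\mathrm{Sym}(O)$. Then $A$ acts trivially.

*Proof.* We use induction on $|O|$. If $|O|>1$, take a system of at least two blocks on which $PA$ acts primitively. This primitive group has a nontrivial normal 2-subgroup. So it is affine of degree $2^l$, with $l\le K\log_2M$, and has order at most $2^{l(l+1)}<|A|$. As $A$ is simple, it fixes every block. Apply the induction hypothesis to each block and its stabiliser in $P$. ∎

**Lemma 9.** Let $S$ be a set of at most $M^\kappa$ objects, where $\kappa\le K$. For each $x\in S$, the set $\mathrm{bad}(x)\setminus\mathrm{bad}(S)$ has weight at most $\kappa$.

*Proof.* Let $N$ be the product of the $N_f$ with $f\notin\mathrm{bad}(S)$, and put $N_0=N\cap\Gamma_0$. Then $N/N_0$ is the direct product of the corresponding alternating groups. The stabiliser $H\le N/N_0$ of the orbit $O=N_0x$ has index at most $M^\kappa$.

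Consider a direct factor $A=\mathrm{Alt}(U_f^i)$. If $H$ projects onto $A$, then $H\cap A$ is normal in $A$ and has index at most $M^\kappa<|A|$, so $A\le H$. Otherwise the projection has index at least $M^{w(f)}$. The index of $H$ is at least the product of the indices of its projections.

Hence, apart from factors $f$ of total weight at most $\kappa$, both alternating groups of $f$ lie in $H$. For such $f$, the group $N_f$ stabilises $O$. By Lemma 8, every $G$-conjugate of $\mathrm{Alt}(U_f^i)$ acts trivially on $O$. So $N_f$ fixes $x$. ∎

In particular, $\Omega$ and all atoms are 9-tame.

**Lemma 10.** Suppose $\gamma\in G\cap\Gamma_0$ moves only vertices of one instance that know $f$, and does not depend on their $f$-position. Then $\gamma\in N_f$.

*Proof.* Let $\gamma_u$ act as $\gamma$ on the vertices with $f$-position $u$, and trivially elsewhere. An arc inside an instance leads to a vertex that knows a subset of the same factors, at the same positions. Hence $\gamma_u\in G$.

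The $\gamma_u$ commute with each other. The alternating group on the $f$-positions of the instance fixes its label, which comes from the other family. It therefore permutes the $\gamma_u$ by conjugation, and $\gamma_u\gamma_{u_0}^{-1}\in N_f$. The exponent of $\Gamma_0$ divides $2^{q+1}$, which divides $M^{w(f)}$. So $\gamma=\prod_u\gamma_u\gamma_{u_0}^{-1}\in N_f$. ∎

A *frame* is a pair $W=(D,E)$, where $D$ is a set of fewer than $r$ pieces and $E$ is a window. Its vertices, in all instances, are

- the piece vertices of $D$, and
- the vertices of unknowns that have scope inside $D$ and lie on an edge of $E$ or at a heavy site.

Unions and inclusions of frames are componentwise. Let $G^c_W$ be the subgroup of $G^c$ that is trivial on the vertices of $W$.

**Lemma 11.** Every tame object $a$ lies in $\mathcal H$. It has a frame $W(a)=(D,E)$, constant on its $G$-orbit, such that:

- $e(a)\subseteq E$, $|E|\le2Kn$, $|D|\le Kd$, and $D$ meets at most $K$ nodes;
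- $G^c_{W(a)}$ fixes $a$;
- if $a$ is an atom, every element of $\Gamma_0$ that is trivial on $W(a)$ fixes $a$.

*Proof.* For an atom take its scope (empty for positions and labels) and $e(a)$. Now let $a$ be a set, put $\kappa=K/3$, and call the factors outside $\mathrm{bad}(a)$ *good*.

*The frame.* There are at most $\kappa n^2$ bad triples. In each gadget choose a site $s_0$ lying in the fewest bad triples, and put the edge $ss'$ into $E_1$ when $\{s_0,s,s'\}$ is a bad triple. By averaging, $|E_1|\le3\kappa n=Kn$.

For each node choose a piece $p_0$ lying in the fewest bad pairs. If the node is bad, put into $D$ all $p$ for which $\{p,p_0\}$ is a bad pair. Then $|D|\le2\kappa d$, and $D$ meets at most $\kappa$ nodes. Every piece outside $D$ knows a good factor, namely its node or a pair containing $p_0$.

Make these choices as a function of $\mathrm{bad}(a)$, and set $W(a)=(D,E_1\cup e(a))$.

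*Translations.* Let $z\in Z$ be supported in one gadget of one instance. To each block of $z$ we attach a *cone* in $Z$.

- For a flow block on an edge $ss'$ not containing $s_0$, copy its values to all three edges of the triangle $s_0ss'$.
- For a site block $\eta$ at $s\ne s_0$, place $\eta$ at $s$ and at $s_0$, and place the flow $L\eta$ on $ss_0$.

After all cones are subtracted from $z$, only site values at $s_0$ and flows on edges at $s_0$ can remain. The equations at the other sites force these flows to vanish. Some good triple contains $s_0$, so the remainder fixes $a$ by Lemma 10.

The cone of a block on an edge outside $E_1$ lies within a good triple. So does the cone of a block at an $E_1$-light site $s$, because some edge $ss'$ with $s'\ne s_0$ is outside $E_1$. By Lemma 10 these cones fix $a$. Thus $Z_{E_1}$ fixes $a$. Applying this throughout $\mathrm{TC}(a)$ gives $a\in\mathcal H$.

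Suppose now that $z$ is constant, and consider a block whose scope contains a piece $p\notin D$. Every vertex moved by its cone has $p$ in its scope, and so knows a good factor of $p$. This cone also fixes $a$. Hence $Z\cap G^c_{W(a)}$ fixes $a$.

*Shifts.* Let $yg\in G^c_{W(a)}$. Then $g$ vanishes on $D$, and $\hat g=0$. So $g$ is a sum of shifts as in Lemma 4(c), for pairs $\{p,p_0\}$ disjoint from $D$. Their lifts are trivial on $W(a)$. They fix $a$ by Lemma 10, because the node or the pair is good. Dividing by these lifts leaves an element of $Z\cap G^c_{W(a)}$. ∎

## 6. Linear algebra does not see the twist

Fix $t=t_\beta$. A *local isomorphism over $E$* is a constant $\sigma\in\Gamma_0$ with $\delta=\sigma\cdot t_0+t\in\mathcal T_E$. It acts on $\mathcal H_E$ by
$$[\sigma]=\tau_\delta\,\sigma.$$
When $t=t_0$ we call it a *local automorphism*. "Over a frame" means over its window.

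By Lemmas 5(a) and 6(b), $\sigma$ can be *extended* to any larger window by multiplying it with a constant element of $Y_E$. This changes neither $[\sigma]$ on $\mathcal H_E$ nor $\sigma$ on any frame $(D,E)$. By Lemma 6(a), $[\sigma\gamma]=[\sigma]\gamma$ for $\gamma\in G^c$. Also $[\sigma]^{-1}[\sigma']=[\sigma^{-1}\sigma']$, where $\sigma^{-1}\sigma'$ is a local automorphism.

A local isomorphism may violate the hidden constraints. The next lemma shows that tame objects cannot detect this.

**Lemma 12.** Let $\sigma,\sigma'$ be local isomorphisms over a frame $W=(D,E)$. There is $\gamma\in G^c$ with $\sigma'=\sigma\gamma$ on $W$. For any such $\gamma$ and any tame $a$ with $W(a)\subseteq W$, we have $[\sigma']a=[\sigma]\gamma a$.

*Proof.* It suffices to prove two claims about a local automorphism $\sigma=yg$.

*Claim 1: $\sigma$ agrees on $W$ with an element of $G^c$.* Every node has a piece outside $D$. So by Lemma 4(c), some element of $G^c$ has the same shift as $g$ on $D$. We may therefore assume that $g$ vanishes on $D$.

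Choose a constant $y_0$ with $t'=t_0+\partial y_0\in\mathcal T_E$, and put $y_1=y+y_0+gy_0g^{-1}$. Then $y_1$ agrees with $y$ on $W$, and
$$\partial y_1=(\sigma\cdot t_0+t_0)+t'+g_*t'\in\mathcal T_E.$$
By Lemma 5(b), $y_1$ differs from a constant $z\in Z$ by an element of $Y_E$. So $\sigma=z$ on $W$.

*Claim 2: if $\sigma$ is over $W(a)$ and trivial on $W(a)$, then $[\sigma]a=a$.* We use induction on $a$. For atoms, apply Lemmas 11 and 6(d). For a set $a$ and $b\in a$, extend $\sigma$ to $W(a)\cup W(b)$, and take $\gamma\in G^c$ that agrees with it there. Then $\gamma$ fixes $a$, and by induction $[\sigma]\gamma^{-1}b=b$. Since $\gamma^{-1}b\in a$, we get $b\in[\sigma]a$. So $a\subseteq[\sigma]a$, and the two sets have the same cardinality. ∎

A *measure* will mean an integer-valued function on a finite set whose values sum to $1$. Negative values are allowed. We write $\langle x\rangle$ for a point mass.

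**Lemma 13.** There is a measure $\omega$ on $R^T$, supported on $\xi_{\rm root}=2^{q-1}$, with the following property. For any set $S$ of at most $h$ nodes, take the marginal of $\omega$ on the variables of the constraints $\alpha_v=0$, $v\in S$. This marginal is divisible by $2^m$ at every assignment that violates one of these constraints.

*Proof.* For the tree of depth $k$ and each $c\in2^{mk}R$, we construct a measure $\omega_c$ with root value $c$ that has the property for $|S|\le k$. The case $k=h$, $c=2^{q-1}$ is the lemma.

For $k=0$ take $\langle c\rangle$. For $c=0$ take the point mass at zero. Otherwise write $c=2^mc'$ with $c'\in2^{m(k-1)}R$. Let $(c_1,c_2)$ have the measure
$$\nu=\langle0,0\rangle+\sum_{i=0}^{2^m-1}\bigl(\langle ic',c'\rangle-\langle ic',0\rangle-\langle0,c'\rangle+\langle0,0\rangle\bigr),$$
and put $c_3=c-c_1-c_2$. Both $c_1$ and $c_2$ have marginal $\langle0\rangle$. By telescoping, $c_1+c_2$ has marginal $\langle c\rangle+2^m(\langle0\rangle-\langle c'\rangle)$. So each $c_i$ has marginal $\langle0\rangle$ modulo $2^m$. Define
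$$\omega_c=\sum_{c_1,c_2}\nu(c_1,c_2)\;\langle c\rangle\otimes\omega_{c_1}\otimes\omega_{c_2}\otimes\omega_{c_3},$$
with the last three factors on the three subtrees.

If $S$ lies inside one subtree, its marginal is congruent to the point mass at the zero solution. Otherwise each subtree contains at most $k-1$ nodes of $S$. The root constraint always holds, and the induction hypothesis applies to every summand. ∎

Call a frame *small* if $|E|\le8Kn$, $|D|\le4Kd$, and $D$ meets at most $4K$ nodes. A union of four frames $W(a)$ is small. The next lemma turns the congruences of Lemma 13 into exact integrality.

**Lemma 14.** Let $W_0=(D_0,E_0)$ be small. There are a local isomorphism $\sigma_0\in Y$ over $W_0$ and measures $\mu_W$, for all small $W\supseteq W_0$, such that:

- $\mu_W$ is a measure on the restrictions $\sigma|_W$ of the local isomorphisms over $W$ that agree with $\sigma_0$ on $W_0$;
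- for $W\subseteq W'$, restriction maps $\mu_{W'}$ to $\mu_W$.

*Proof.* We treat each instance separately and take products. If its bit is $0$, use the identity. Suppose its bit is $1$.

In each gadget $j$ choose an $E_0$-light site $s_j$. Let $y^0$ and $y^1$ be constant flows that move $t_0$ and $t$, respectively, to the sites $s_j$. Put $\sigma_0=y^1y^0$.

Choose one piece outside $D_0$ at each node. For $\xi\in R^T$, let $g_\xi$ shift these pieces by $\xi$. The discrepancy
$$\rho_j(\xi)=(g_\xi)_*x_j^0+x_j^1$$
depends only on the variables of $\alpha_j$.

Let $W=(D,E)\supseteq W_0$ be small. Let $\Theta_j(E)$ be the affine space of scalar $\mathbb F_2$-flows $\theta$ on the edges of gadget $j$ such that $\theta$ vanishes on $E_0$ and $\partial\theta+1_{s_j}$ is supported on $E$-light sites. We have $0\in\Theta_j(E_0)$. For $E\subseteq E'$, the path argument of Lemma 5 shows that $\Theta_j(E')$ and $\Theta_j(E)$ have the same restrictions to $E$. So these spaces are nonempty, and their uniform distributions induce the same distribution of $\theta|_E$.

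Draw $\xi$ from $\omega$. Then define a translation $y$, independently in each gadget, as follows.

- If $\xi$ satisfies constraint $j$ of $\Sigma_1$, then $\rho_j(\xi)=L\eta$ by Lemma 3. Choose $\eta$ as a function of $\rho_j(\xi)$, and place it at $s_j$.
- Otherwise choose $\theta_j\in\Theta_j(E)$ uniformly, and place the flow $\rho_j(\xi)$ on every edge where $\theta_j=1$.

Then $\sigma=y^1\,y\,g_\xi\,y^0$ is a local isomorphism over $W$ that agrees with $\sigma_0$ on $W_0$. Let $\mu_W$ be the signed distribution of $\sigma|_W$. These distributions have total mass $1$ and are compatible with restriction. It remains to show that they are integral.

Let $S$ consist of the nodes met by $D$ and the indices of the gadgets met by $E$, with the root in place of $*$. Then $|S|\le h$. The conditional distribution of $\sigma|_W$ given $\xi$ depends only on the variables of the constraints in $S$. Group the terms by the assignment to these variables, and recall that constraint $*$ holds on the support of $\omega$.

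If the assignment satisfies all constraints in $S$, the conditional distribution is a point mass, and its weight is an integer. Otherwise its weight is divisible by $2^m$ by Lemma 13. The conditional probabilities have denominators dividing $2^{|E|}$, and $|E|\le m$. So every group contributes integers. ∎

**Proposition 15.** Let $X,S$ be tame, let $t$ be admissible, and let $(X',S')$ be a $t$-realisation of $(X,S)$. The two encoded lists of matrices are simultaneously similar modulo every positive integer.

*Proof.* All realisations for right-hand sides of one type are $Y$-translates of each other, and a translation only renames rows and columns. So we may assume that $t=t_\beta$ and $(X',S')=[\sigma_0](X,S)$, where $\sigma_0$ is given by Lemma 14 for $W_0=W(X)\cup W(S)$. All local isomorphisms below agree with $\sigma_0$ on $W_0$.

The 2-group $H=G^c_{W_0}$ fixes $X$ and $S$. By Lemma 12, every such $[\sigma]$ maps $(X,S)$ to $(X',S')$. For $x\in X$ and $W\supseteq W_0\cup W(x)$, the element $[\sigma]x\in X'$ depends only on $\sigma|_W$. Every $x'\in X'$ arises in this way: extend $\sigma_0$ over $e(x')$, take the preimage $x$, and extend over $W(x)$.

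If $[\sigma]x=[\sigma']z$, extend both maps to $W_0\cup W(x)\cup W(z)$. Lemma 12 then gives $z\in Hx$. Hence $X'$ is partitioned into sets $O'$, one for each $H$-orbit $O=Hx$, and every $[\sigma]$ over $W_0\cup W(x)$ maps $O$ bijectively onto $O'$.

For an $H$-invariant matrix $B$ on $X$, define $B'$ on $X'$ by
$$B'([\sigma]x,[\sigma]z)=B(x,z),$$
where $\sigma$ is over $W_0\cup W(x)\cup W(z)$. This is well defined by Lemma 12. By Lemma 6(d), $[\sigma]$ preserves tuples, numbers and membership. So $B\mapsto B'$ sends the matrices encoded by $(X,S)$ to those encoded by $(X',S')$.

Define the integer matrix
$$\Phi(x',x)=\mu_W\{\sigma:[\sigma]x=x'\},$$
using any small $W\supseteq W_0\cup W(x)$. Let $x'\in(Hx)'$, $z\in X$ and $W=W_0\cup W(x)\cup W(z)$. Then
$$(\Phi B)(x',z)=\sum_\sigma\mu_W(\sigma)\,B([\sigma]^{-1}x',z)=\sum_\sigma\mu_W(\sigma)\,B'(x',[\sigma]z)=(B'\Phi)(x',z).$$

*The prime 2.* The matrix $\Phi$ is block diagonal, with blocks $O\to O'$. Each block is a bijection composed with an element of $\mathbb Z[H]$ whose coefficients sum to $1$. The augmentation ideal of $\mathbb F_2[H]$ is nilpotent, so $\det\Phi$ is odd. This gives similarity modulo every power of $2$, and over $\mathbb Q$.

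*An odd prime $\ell$.* Let $\mathcal A$ be the ring of $H$-invariant matrices over the $\ell$-adic integers $\mathbb Z_\ell$. Through $B$ and $B'=\Phi B\Phi^{-1}$, both $\mathbb Z_\ell^X$ and $\mathbb Z_\ell^{X'}$ are $\mathcal A$-lattices, and they are isomorphic over $\mathbb Q_\ell$. Such lattices have reductions modulo $\ell$ with the same composition factors [CR, §16].

The ring $\mathcal A/\ell\mathcal A=\mathrm{End}_H(\mathbb F_\ell^X)$ is semisimple by Maschke's theorem, so the reductions are isomorphic. By lifting idempotents [CR, §6], there is a projective $\mathcal A$-lattice with this reduction. It maps onto both lattices by Nakayama's lemma. These maps are isomorphisms because the ranks agree. This gives similarity modulo every power of $\ell$.

The Chinese remainder theorem finishes the proof. ∎

## 7. Symmetric choice does not enlarge supports

**Proposition 16.** Let $t$ be rigid, and let $C\in\mathcal H$ be a set with $|C|\le M^K$. Suppose that a $t$-realisation $C'$ of $C$ is an orbit of a group of automorphisms of $\mathfrak A(t)$. Then $\mathrm{bad}(c)\subseteq\mathrm{bad}(C)$ for every $c\in C$.

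*Proof.* Since $\Gamma$ preserves $e$, all $c'\in C'$ have the same $e(c')$. Put $E=e(C')\cup e(c')$. Let $P$ be the group of permutations of $\mathcal H_E$ generated by $\Gamma_0$ and the maps $\tau^E_\delta$. By Lemma 6(a), $P$ is a quotient of $\mathcal T_E\rtimes\Gamma_0$. So it is a 2-group, and $\Gamma$ normalises it.

The realisation is given by an element of $P$. By Lemma 6(d), its inverse maps the members of $C'$ bijectively onto those of $C$. By (1), the setwise stabiliser of $C'$ in $P$ is transitive on $C'$. Hence the setwise stabiliser of $C$ in $P$ is transitive on $C$.

If $f\notin\mathrm{bad}(C)$, then $N_f$ acts on $C$ and normalises this transitive 2-group. By Lemma 8, each of the alternating groups that generate $N_f$ acts trivially on $C$. ∎

## 8. Proofs of the theorems

We show that the evaluations of an expression on all rigid structures are realisations of a single formal evaluation.

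**Proposition 17.** For every term $\mathsf s$ of $\mathcal L$ and every $\kappa$ there is $\kappa'$ such that the following holds for all sufficiently large $K$. For each tuple $\bar a$ of $\kappa$-tame objects there is a $\kappa'$-tame object $\mathsf s^\circ(\bar a)$ such that
$$\mathsf s^{\mathfrak A(t)}(\bar a')=v'$$
whenever $t$ is rigid and $(\bar a',v')$ is a $t$-realisation of $(\bar a,\mathsf s^\circ(\bar a))$.

Likewise, for every formula $\varphi$, every $\kappa$ and all sufficiently large $K$, the truth value of $\varphi(\bar a')$ in $\mathfrak A(t)$ is a function $\varphi^\circ(\bar a)$ of $\bar a$ alone.

*Proof.* We first note a consequence of the statement. The object $\mathsf s^\circ(\bar a)$ is unique, as one sees by realising two candidates together with $\bar a$. The group $G$ permutes the rigid right-hand sides, and evaluation is invariant under isomorphisms. By Lemma 7(d) and uniqueness, $\mathsf s^\circ$ and $\varphi^\circ$ are $G$-equivariant. In particular,
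$$\mathrm{bad}(\mathsf s^\circ(\bar a))\subseteq\mathrm{bad}(\bar a). \tag{3}$$

We now use induction on expressions. None of the tameness constants depends on $K$. We take $K$ larger than three times each of them and larger than all tuple lengths that occur.

*Basic operations, atomic formulas and connectives.* Apply the ordinary operation of $\mathfrak A(t_0)$ to the formal values, and use Lemma 7(c). Recall that $\Omega$ is 9-tame.

*Linear-algebraic predicates.* Apply the predicate to the formal values, and use Proposition 15.

*Comprehension.* Take
$$\{\mathsf s^\circ(\bar a,b):b\in\mathsf r^\circ(\bar a),\ \varphi^\circ(\bar a,b)\}.$$
Its members are tame by induction. By equivariance its bad set lies in $\mathrm{bad}(\bar a)$. Correctness follows from the two directions of Lemma 7(b).

*Iteration.* Choose $\kappa_0$, depending only on the polynomial, with $p(|\Omega|)\le M^{\kappa_0}$. Put $\kappa_1=|\bar a|\kappa+\kappa_0$. Lemma 9, applied to $\mathrm{TC}(b)$, gives
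$$\mathrm{bad}(b)\subseteq\mathrm{bad}(\bar a)\ \text{ and }\ |\mathrm{TC}(b)|\le p(|\Omega|)\quad\Longrightarrow\quad b\text{ is }\kappa_1\text{-tame}. \tag{4}$$
Use the induction hypothesis for the step term with parameter $\kappa_1$. Set $b_0=\emptyset$ and $b_{i+1}=\mathsf s^\circ(\bar a,b_i)$. By (3) and (4), every state remains $\kappa_1$-tame until the size bound is exceeded.

The actual states realise the formal states jointly with $\bar a$. By Lemma 7(c), the two sequences reach a fixed point, or exceed a bound, at the same step. Take the resulting fixed point, or $\emptyset$, as the formal value.

*Choice.* Take $\kappa_1$ as above. A *formal run* is a run for $\mathsf r^\circ$ and $\mathsf s^\circ$, within the polynomial bounds, in which every choice satisfies $\mathrm{bad}(c_i)\subseteq\mathrm{bad}(\bar a)$. By (3) and (4), its states and choice sets are $\kappa_1$-tame. Declare the formula formally true if some formal run ends in a state satisfying $\varphi^\circ$.

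By Lemma 7(b), an accepting formal run can be realised step by step as an accepting run on $\bar a'$ in any rigid $\mathfrak A(t)$.

Conversely, take an accepting run $b'_0,c'_0,b'_1,\dots$ on $\bar a'$ in a rigid $\mathfrak A(t)$. Suppose we have a formal run up to $b_i$ such that $(\bar a',b'_i)$ realises $(\bar a,b_i)$. The actual choice set realises $C=\mathsf r^\circ(\bar a,b_i)$. By Lemma 7(b), the actual choice $c'_i$ realises some $c_i\in C$, jointly with the preceding objects.

The actual choice set is an orbit, because the run is accepting. So Proposition 16 and (3) give
$$\mathrm{bad}(c_i)\subseteq\mathrm{bad}(C)\subseteq\mathrm{bad}(\bar a).$$
Thus $b_{i+1}=\mathsf s^\circ(\bar a,b_i,c_i)$ continues the formal run, and $b'_{i+1}$ realises it. We obtain an accepting formal run. ∎

**Proof of Theorem 1.** Let $\varphi$ be a sentence of $\mathcal L$, and take $K$ as in Proposition 17. Choose linear orders on all position sets, and let $\beta$ encode them on the labels. Put $\beta(V_0)=0$. The two choices of $\beta(V_1)$ give two rigid structures. They agree on $\varphi$ by Proposition 17, and they differ on $Q$ by (2). ∎

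**Proof of Theorem 2.** A linear-algebraic quantifier applies a linear-algebraic predicate to $0/1$ matrices on tuples that are defined by formulas. Ordinary and counting quantifiers are special cases, through ranks of diagonal matrices.

Repeat the induction of Proposition 17 for tuples $\bar a$ of at most $k$ atoms. Infinite conjunctions and disjunctions cause no difficulty. At a quantifier, form the codes $X,S$ from the formal truth values, as in the comprehension step. Their bad sets lie in $\mathrm{bad}(\bar a)$, and each of their members involves at most $k$ atoms. So they are $9k$-tame, whatever the formula, and Proposition 15 applies.

Hence one value of $K$ works for all $k$-variable formulas, and the two structures above agree on all such sentences. ∎
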